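\documentclass{siamltex}
\usepackage{amsmath,amssymb}

\newtheorem{fact}{Fact}
\newtheorem{construction}{Construction}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{Separating Random Rotations via Irrational Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how small the members of a family of integer polynomials can be at a random real point. Suppose that the $n$th family has $e^{O(n)}$ nonzero members in $m$ variables, with degree $O(n)$ and coefficients of absolute value $e^{O(n)}$. We show that at almost every point, every member has absolute value at least $\exp(-O(n^{2-1/(m+1)}))$, and that this exponent is best possible. The classical argument gives the exponent $2$. Our proof adapts an idea of Chen and Kao: it evaluates at an algebraic point where vanishing is impossible and uses the fact that the product of the conjugate values is a nonzero integer. There are two applications. The first concerns the Diophantine problem of Gamburd, Jakobson, and Sarnak. For almost every pair of rotations of $\RR^3$, every nonempty reduced word of length $n$ lies at distance at least $\exp(-O(n^{7/4}))$ from the identity. This improves the bound $\exp(-O(n^2))$ proved by Kaloshin and Rodnianski in 2001, although it falls short of the conjectured $\exp(-O(n))$. The second gives an exponent below $2$ for random tuples of unitary or real matrices of any dimension.
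\end{abstract}

\pagestyle{myheadings}
\markboth{\sc separating random rotations}{\sc separating random rotations via irrational numbers}

\section{Introduction}\label{sec:intro}
Questions about random walks on groups and about quantum gates often depend on how close a product of $n$ fixed matrices can come to the identity without being equal to it. Gamburd, Jakobson, and Sarnak \cite{GJS} call a tuple in $\SU(2)$ {\em Diophantine} if this distance is always at least $e^{-O(n)}$. They showed that tuples with algebraic entries are Diophantine, and asked whether almost every tuple is. The expected answer is yes. By a theorem of Bourgain and Gamburd \cite{BG}, it would imply that almost every pair has a spectral gap.

Each product is described by an integer polynomial in a few parameters, with degree $O(n)$ and coefficients $e^{O(n)}$. The task is therefore to bound $e^{O(n)}$ polynomials from below at one random point. The classical method treats them one at a time. A polynomial of degree $n$ may behave like an $n$th power, so it may be smaller than $e^{-s}$ on a set of measure about $e^{-s/n}$. A union bound over the family then requires $s$ to be of order $n^2$. By an argument of this kind, Kaloshin and Rodnianski \cite{KR} proved the bound $e^{-O(n^2)}$ for almost every pair of rotations. We know of no later improvement of the exponent $2$.

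In \S\ref{sec:GEN}, we develop a methodology that lowers this exponent. It starts from the identity test of Chen and Kao \cite{CK}, which rests on two observations. A polynomial cannot vanish at a point whose coordinates generate field extensions of degrees larger than its own degrees. Moreover, the product of its conjugate values is a nonzero integer, which limits how small those values can be. Chen and Kao are free to choose their point, and they use sums of square roots. Our point $\xi$ is given and transcendental. We perturb a system of radicals so that it has a root $\alpha$ extremely close to $\xi$, and we expand the polynomial in powers of the equations of $\alpha$. The two observations then apply to the coefficients of this expansion. They show that near $\xi$, no integer polynomial behaves like a very high power. The methodology has two features:
\begin{itemize}
\item For $e^{O(n)}$ polynomials in $m$ variables, it replaces the exponent $2$ by $2-\frac{1}{m+1}$.
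\item It is optimal. If only the degrees, the coefficient sizes, and the number of the polynomials are known, then the bound cannot be improved beyond the constant in the exponent.
\end{itemize}

We use one deep result, Mikhailov's theorem on the transcendence type of almost all real points \cite{Mikhailov}, whose complex analogue is due to Amoroso \cite{Amoroso}. Several other ingredients have earlier sources. Bounding a single conjugate by means of the norm goes back to Liouville. Replacing a transcendental point by nearby algebraic points, and estimating small values together with multiplicities, are established techniques in transcendence theory \cite{LR,Philippon}. The Eisenstein-type congruences in our construction follow Davenport and Schmidt \cite{DS}.

We give two applications. In \S\ref{sec:ROT}, we prove the bound $\exp(-O(n^{7/4}))$ for almost every pair in $\SU(2)$ or $\SO(3)$. This does not settle the question of Gamburd, Jakobson, and Sarnak, which asks for the exponent $1$. By our optimality result, any exponent below $\frac74$ must use more about words than the size and the number of their polynomials. In \S\ref{sec:MAT}, we obtain an exponent below $2$ for every rationally parametrized family of matrices, and hence for almost every tuple in $\UU(d)$, $\SU(d)$, or $\GL_d(\RR)$.

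\section{A general methodology for bounding polynomials from below}\label{sec:GEN}
We fix an integer $m\geq1$ and adopt the following conventions.
\begin{itemize}
\item Polynomials lie in $\ZZ[x_1,\ldots,x_m]$ unless stated otherwise, and $\deg$ is the total degree.
\item Let $L(P)$ be the sum of the absolute values of the coefficients of $P$. The {\em size} of $P\neq0$ is $t(P)=\deg P+\ln L(P)$. Note that $t(PQ)\leq t(P)+t(Q)$.
\item For a multi-index $\nu$, let $|\nu|=\nu_1+\cdots+\nu_m$ and $P_\nu=\partial^\nu P/\nu!$. Thus $P(x+u)=\sum_\nu P_\nu(x)u^\nu$.
\item Let $\|\cdot\|_\infty$ be the maximum norm on $\CC^m$, and also the induced matrix norm.
\item Let $\Omega=[3,4]^m$. For an integer $c\geq1$, let $\Omega_c$ be the closed set of all $\xi\in\Omega$ such that $|P(\xi)|\geq\exp(-c\,t(P)^{m+1})$ for every $P\neq0$.
\item The constants $C_1,C_2,C_3,\beta$, and the thresholds implicit in the word ``large,'' depend only on $m$ and $c$.
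\end{itemize}

\begin{fact}[Mikhailov \cite{Mikhailov}]\label{fact:type}
For almost every $\xi\in\RR^m$, there is a constant $c>0$ such that every nonzero $P\in\ZZ[x_1,\ldots,x_m]$ satisfies
\[
\ln|P(\xi)|\geq-c\,(\deg P+\ln H(P))^{m+1},
\]
where $H(P)$ is the largest absolute value of a coefficient of $P$.
\end{fact}

Since $H(P)\leq L(P)$, the sets $\Omega_c$ cover almost all of $\Omega$. Fact~\ref{fact:type} by itself gives only the exponent $m+1$. We apply it to polynomials much smaller than the ones we wish to bound. The first three lemmas use it to show that the values of such polynomials at $\xi$ are very dense.

\begin{lemma}\label{lem:dirichlet}
For every $\xi\in\Omega$ and every large integer $D$, there is $Q\neq0$ with $t(Q)\leq3D$ and $|Q(\xi)|\leq\exp(-D^{m+1}/(2\cdot m!))$.
\end{lemma}
\begin{proof}
This is Dirichlet's pigeonhole argument. Let $M=\binom{D+m}{m}$, so that $D^m/m!\leq M\leq(D+1)^m$. There are $2^{DM}$ polynomials of degree at most $D$ with coefficients in $\{0,\ldots,2^D-1\}$. Their values at $\xi$ lie in $[0,M8^D]$. Hence two of them have a difference $Q$ with $|Q(\xi)|\leq M8^D/(2^{DM}-1)$. Also $t(Q)\leq D+\ln(M2^D)$. Since $\ln2>\frac12$, both claims follow for large $D$.
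\end{proof}

\begin{lemma}\label{lem:scale}
There is $C_1\geq1$ such that for every $\xi\in\Omega_c$ and every real $\tau\geq0$, some $Q\neq0$ satisfies
\[
t(Q)\leq C_1\tau^{1/(m+1)}\qquad\mbox{and}\qquad e^{-\tau}\leq|Q(\xi)|\leq C_1e^{-\tau}.
\]
\end{lemma}
\begin{proof}
Let $D=\lfloor\frac13(\tau/c)^{1/(m+1)}\rfloor$. There are $\tau^*>0$ and $\kappa\in(0,1)$, depending only on $m$ and $c$, such that for $\tau\geq\tau^*$, Lemma~\ref{lem:dirichlet} applies to $D$ and $D^{m+1}/(2\cdot m!)\geq\kappa\tau$. It gives a polynomial $Q_1$ with $t(Q_1)\leq(\tau/c)^{1/(m+1)}$. As $\xi\in\Omega_c$, we have
\[
e^{-\tau}\leq|Q_1(\xi)|\leq e^{-\kappa\tau}.
\]
Thus $\tau_1=\tau+\ln|Q_1(\xi)|$ lies in $[0,(1-\kappa)\tau]$. Repeat this step with $\tau_1$ in place of $\tau$, and so on, until $\tau_j<\tau^*$. Let $Q=Q_1\cdots Q_j$, where $Q=1$ if $\tau<\tau^*$ from the start. Then $e^{-\tau}\leq|Q(\xi)|\leq e^{\tau^*}e^{-\tau}$ and
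\[
t(Q)\leq\sum_{i\geq0}\left((1-\kappa)^i\tau\right)^{1/(m+1)}.
\]
The series is geometric, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:dense}
There is $\beta>0$ such that for every $\xi\in\Omega_c$, every $y\in[0,1)$, and every large integer $D$, some polynomial $R$ satisfies
\[
\deg R\leq D/4,\qquad L(R)\leq e^{D/4},\qquad |y-R(\xi)|\leq\tfrac14\exp(-\beta D^{m+1}).
\]
\end{lemma}
\begin{proof}
Let $T=\lfloor(D/(8C_1))^{m+1}\rfloor$. For $j=1,\ldots,T$, let $Q_j$ be given by Lemma~\ref{lem:scale} with $\tau=j$. Then $t(Q_j)\leq D/8$. Set $y_0=y$ and $y_j=y_{j-1}-u_jQ_j(\xi)$, where $u_j$ is an integer nearest to $y_{j-1}/Q_j(\xi)$. Then $|y_j|\leq C_1e^{-j}$ for all $j\geq0$, and so $|u_j|\leq eC_1+1$.

Let $R=\sum_ju_jQ_j$. Its degree is at most $D/8$, and $L(R)\leq T(eC_1+1)e^{D/8}$. Finally, $|y-R(\xi)|=|y_T|\leq C_1e^{-T}$. The lemma follows for large $D$ with $\beta=\frac12(8C_1)^{-(m+1)}$.
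\end{proof}

With Lemma~\ref{lem:dense} at hand, we can place a point of known algebraic structure next to $\xi$.

\begin{construction}\label{con}\rm
The input is a point $\xi\in\Omega_c$ and a large integer $D$. Let $r=\exp(-\beta D^{m+1})$. The symbols $x_0$, $\xi_0$, and $\alpha_0$ all stand for the constant $2$.
\begin{enumerate}
\item For $i=1,\ldots,m$, write $(\xi_i^D-\xi_{i-1})/4=b_i+y_i$ with $b_i\in\ZZ$ and $y_i\in[0,1)$.
\item Let $R_i$ be the polynomial given by Lemma~\ref{lem:dense} for $y_i$.
\item Let $E_i=x_{i-1}+4b_i+4R_i$ and $F_i=x_i^D-E_i$. Write $F=(F_1,\ldots,F_m)$.
\item\label{step:root} Let $\alpha\in\RR^m$ be a zero of $F$ with $\|\alpha-\xi\|_\infty\leq r$.
\end{enumerate}
\end{construction}

We have $0\leq4b_i\leq4^D$ and $F_i(\xi)=4(y_i-R_i(\xi))$. Hence, for large $D$,
\begin{equation}\label{eq:basic}
\deg E_i\leq D/4,\qquad L(E_i)\leq5^D,\qquad |F_i(\xi)|\leq r.
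\end{equation}
The next lemma justifies Step~\ref{step:root}.

\begin{lemma}\label{lem:root}
The zero $\alpha$ exists. The Jacobian matrix $J=F'(\alpha)$ is invertible, and $\|J^{-1}\|_\infty\leq1$.
\end{lemma}
\begin{proof}
Let $B=\{x\in\RR^m:\|x-\xi\|_\infty\leq r\}$. Let $\Lambda$ be the diagonal matrix with entries $D\xi_i^{D-1}\geq3^{D-1}$. On $B$, all coordinates are at most $5$. Since $(5e)^{1/4}<2$, for large $D$ we have
\[
\sum_j|\partial_jE_i(x)|\leq1+D(5e)^{D/4}\leq2^D\qquad(x\in B).
\]
Also $|(x_i/\xi_i)^{D-1}-1|\leq e^{Dr}-1$ on $B$, and this tends to $0$ as $D$ grows. Therefore $\|\Lambda^{-1}F'(x)-I\|_\infty\leq\frac12$ on $B$.

The map $x\mapsto x-\Lambda^{-1}F(x)$ is thus $\frac12$-Lipschitz on $B$. By (\ref{eq:basic}), it moves $\xi$ by at most $r/2$. So it maps $B$ into itself and has a fixed point $\alpha$, which is a zero of $F$. Finally, $\|J^{-1}\|_\infty\leq2\|\Lambda^{-1}\|_\infty\leq1$.
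\end{proof}

Call a polynomial {\em reduced} if its degree in each variable is less than $D$. For a multi-index $\gamma$, let $F^\gamma=F_1^{\gamma_1}\cdots F_m^{\gamma_m}$.

\begin{lemma}\label{lem:expand}
Every polynomial $P$ of degree at most $n$ can be written as
\[
P=\sum_{|\gamma|\leq n/D}S_\gamma F^\gamma,
\]
where each $S_\gamma$ is reduced, $\deg S_\gamma\leq n$, and $L(S_\gamma)\leq36^nL(P)$.
\end{lemma}
\begin{proof}
Introduce new variables $z_1,\ldots,z_m$ and the rewriting rule $x_i^D\to z_i+E_i(x)$. The rule does not change the polynomial obtained by substituting $z=F(x)$. In each round, apply it once to every monomial that is divisible by some $x_i^D$.

An application lowers the $x$-degree of a monomial by at least $D/2$. So the process stops after at most $2n/D$ rounds. By (\ref{eq:basic}), each round multiplies $L$ by at most $1+5^D\leq6^D$. Moreover, the $x$-degree of a monomial plus $D$ times its $z$-degree never exceeds $n$. Let $S_\gamma$ be the coefficient of $z^\gamma$ in the final polynomial.
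\end{proof}

The next lemma is the counterpart of the two observations of Chen and Kao \cite[\S2]{CK}.

\begin{lemma}\label{lem:norm}
If $S$ is nonzero and reduced, then $|S(\alpha)|\geq\left(25^{\deg S}L(S)\right)^{-D^m}$.
\end{lemma}
\begin{proof}
Since $F(\alpha)=0$, Lemma~\ref{lem:expand} shows that $\ZZ[\alpha]$ is spanned over $\ZZ$ by the $D^m$ reduced monomials in $\alpha$. Hence every $\alpha_i$ is an algebraic integer, and $\QQ(\alpha)$ has degree at most $D^m$.

We first show that $S(\alpha)\neq0$. Let $v$ be a valuation of $\QQ(\alpha)$ extending the $2$-adic valuation, with $v(2)=1$. The equation $F_i(\alpha)=0$ gives $v(\alpha_i^D-\alpha_{i-1})\geq2$. Starting from $v(\alpha_0)=1$, induction gives $v(\alpha_i)=D^{-i}$. The reduced monomials $\alpha^a$ thus have the valuations $\sum_ia_iD^{-i}$, which are distinct numbers in $[0,1)$. Nonzero integers have integer valuations. So the nonzero terms of $S(\alpha)$ have distinct valuations, and $S(\alpha)\neq0$.

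We next bound the conjugates. Each embedding of $\QQ(\alpha)$ into $\CC$ sends $\alpha$ to a zero $z$ of $F$. Let $Z=\max\{1,\|z\|_\infty\}$. By (\ref{eq:basic}), $Z^D\leq5^DZ^{D/4}$, so $Z\leq25$. Hence every conjugate of $S(\alpha)$ has absolute value at most $25^{\deg S}L(S)$. The product over all embeddings is a nonzero integer, and there are at most $D^m$ embeddings. The lemma follows.
\end{proof}

We now return from $\alpha$ to $\xi$. The next lemma says that some derivative of order $O(n/D)$, rather than $n$, is not too small.

\begin{lemma}\label{lem:jet}
There is $C_2$ with the following property. Let $\xi\in\Omega_c$, let $D$ be a large integer, and let $n\geq D$ be an integer. For every $P\neq0$ with $t(P)\leq n$, there is a multi-index $\lambda$ such that
\[
|\lambda|\leq C_2n/D\qquad\mbox{and}\qquad|P_\lambda(\xi)|\geq\exp(-C_2nD^m).
\]
\end{lemma}
\begin{proof}
Apply Construction~\ref{con}, and expand $P$ by Lemma~\ref{lem:expand}. Let $g\leq n/D$ be the least value of $|\gamma|$ with $S_\gamma\neq0$, and let $\gamma^*$ attain it. Since $25\cdot36\cdot e<e^8$, Lemma~\ref{lem:norm} gives $|S_{\gamma^*}(\alpha)|\geq\exp(-8nD^m)$.

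We have $F(\alpha+u)=Ju+O(\|u\|_\infty^2)$. Comparing the terms of degree $g$ in $P(\alpha+u)$ gives
\[
\sum_{|\nu|=g}P_\nu(\alpha)u^\nu=\sum_{|\gamma|=g}S_\gamma(\alpha)(Ju)^\gamma.
\]
By Cauchy's inequality, there is $w\in\CC^m$ with all $|w_i|=1$ such that
\[
\Bigl|\sum_{|\gamma|=g}S_\gamma(\alpha)w^\gamma\Bigr|\geq|S_{\gamma^*}(\alpha)|.
\]
Take $u=J^{-1}w$. By Lemma~\ref{lem:root}, $\|u\|_\infty\leq1$. Therefore
\begin{equation}\label{eq:atalpha}
\sum_{|\nu|=g}|P_\nu(\alpha)|\geq\exp(-8nD^m).
\end{equation}

By Taylor's formula, $P_\nu(\alpha)=\sum_{\lambda\geq\nu}\binom{\lambda}{\nu}P_\lambda(\xi)(\alpha-\xi)^{\lambda-\nu}$. Since $\sum_\nu\binom{\lambda}{\nu}=2^{|\lambda|}$, this gives
\begin{equation}\label{eq:transfer}
\sum_{|\nu|=g}|P_\nu(\alpha)|\leq2^n\sum_{|\lambda|\geq g}|P_\lambda(\xi)|\,r^{|\lambda|-g}.
\end{equation}
Let $\mu=g+\lceil13n/(\beta D)\rceil$. Then $r^{\mu-g}\leq\exp(-13nD^m)$. Also,
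\[
\sum_\lambda|P_\lambda(\xi)|\leq5^nL(P)\leq(5e)^n.
\]
So the terms with $|\lambda|>\mu$ contribute at most $(10e)^n\exp(-13nD^m)\leq\exp(-9nD^m)$ to the right side of (\ref{eq:transfer}). This is less than half of the bound in (\ref{eq:atalpha}).

There are at most $(n+1)^m$ other nonzero terms. Hence some $\lambda$ with $|\lambda|\leq\mu$ satisfies
\[
|P_\lambda(\xi)|\geq2^{-n-1}(n+1)^{-m}\exp(-8nD^m)\geq\exp(-(m+10)nD^m).
\]
Since $n\geq D$, we have $\mu\leq(2+13/\beta)n/D$. Take $C_2=\max\{m+10,\,2+13/\beta\}$.
\end{proof}

\begin{lemma}\label{lem:measure}
There is $C_3$ with the following property. Let $\rho$ be a large real number, and let $n$ be a positive integer with $\rho\leq n^{m+1}$. For every $P\neq0$ with $t(P)\leq n$, the set
\[
\left\{\xi\in\Omega_c:\ |P(\xi)|<\exp\left(-C_3n\rho^{m/(m+1)}\right)\right\}
\]
has measure at most $2m(n+1)^{m+2}e^{-\rho}$.
\end{lemma}
\begin{proof}
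Let $D=\lceil\rho^{1/(m+1)}\rceil\leq n$ and $C_3=(2^m+1)C_2$. Then
\[
C_2nD^m+C_2n\rho/D\leq C_3n\rho^{m/(m+1)}.
\]
Let $\xi$ lie in the stated set, and take $\lambda$ from Lemma~\ref{lem:jet}. Then $|P(\xi)|<e^{-|\lambda|\rho}|\partial^\lambda P(\xi)|$. Pass from $P$ to $\partial^\lambda P$ by one differentiation at a time. At some step the absolute value at $\xi$ must grow by a factor greater than $e^\rho$. That is, some derivative $Q=\partial^\nu P$ and some index $i$ satisfy
\begin{equation}\label{eq:step}
|Q(\xi)|<e^{-\rho}|\partial_iQ(\xi)|.
\end{equation}

There are at most $m(n+1)^m$ choices of $(\nu,i)$ with $Q\neq0$. Fix one, and fix all coordinates other than the $i$th. Then $Q$ becomes a univariate polynomial $q$ of degree at most $n$. If $q$ is constant, (\ref{eq:step}) never holds. Otherwise $q'/q=\sum_j1/(x-z_j)$, where the $z_j$ are the complex roots of $q$. So (\ref{eq:step}) forces $\xi_i$ to lie within $ne^{-\rho}$ of some $z_j$. Such values of $\xi_i$ have measure at most $2n^2e^{-\rho}$. The lemma follows from Fubini's theorem.
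\end{proof}

\begin{theorem}\label{th:main}
Let $\kappa>0$. For each integer $n\geq2$, let $\rho_n$ satisfy $\ln n\leq\rho_n\leq n^{m+1}$, and let $\FF_n$ be a set of at most $\exp(\kappa\rho_n)$ nonzero polynomials of size at most $\kappa n$. Then for almost every $\xi\in\RR^m$, there is a constant $C$ such that
\[
|P(\xi)|\geq\exp\left(-Cn\rho_n^{m/(m+1)}\right)\qquad\mbox{for all $n\geq2$ and all $P\in\FF_n$.}
\]
In particular, for $\rho_n=n$ the bound is $\exp(-Cn^{2-1/(m+1)})$.
\end{theorem}
\begin{proof}
For $a\in\ZZ^m$, the polynomial $P(x+a)$ has size at most $(1+\ln(1+\|a\|_\infty))\,t(P)$. Countably many integer translates of $\Omega$ cover $\RR^m$. So, after enlarging $\kappa$, it suffices to treat $\Omega$. By Fact~\ref{fact:type}, it suffices to treat each $\Omega_c$.

Fix an integer $K\geq\kappa+m+4$. For all sufficiently large $n$, apply Lemma~\ref{lem:measure} with $Kn$ in place of $n$ and with $\rho=K\rho_n\leq(Kn)^{m+1}$. The points of $\Omega_c$ at which some $P\in\FF_n$ has absolute value less than $\exp(-C_3K^2n\rho_n^{m/(m+1)})$ have measure at most
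\[
2m(Kn+1)^{m+2}e^{(\kappa-K)\rho_n}=O(n^{-2}).
\]
By the Borel--Cantelli lemma, almost every point of $\Omega_c$ belongs to only finitely many of these sets. At almost every point, the finitely many polynomials left over are all nonzero, and we absorb them into $C$.
\end{proof}

The next theorem complements Theorem~\ref{th:main} by showing that it is sharp for every choice of $\rho_n$.

\begin{theorem}\label{th:sharp}
Let $\ln n\leq\rho_n\leq n^{m+1}$. There are constants $\kappa,a>0$ and sets $\FF_n$ as in Theorem~\ref{th:main} with the following property. For every $\xi\in\Omega$ and all sufficiently large $n$, some $P\in\FF_n$ satisfies $|P(\xi)|\leq\exp(-an\rho_n^{m/(m+1)})$.
\end{theorem}
\begin{proof}
We may take $\FF_n$ empty for small $n$. Otherwise, let $D=\lfloor\rho_n^{1/(m+1)}\rfloor$, so that $1\leq D\leq n$. Let $\FF_n$ consist of the powers $Q^{\lfloor n/D\rfloor}$ of all $Q\neq0$ with $t(Q)\leq3D$. Each has size at most $3n$. Their number is at most $(2e^{3D}+1)^{(3D+1)^m}=e^{O(\rho_n)}$. Since $D$ tends to infinity with $n$, Lemma~\ref{lem:dirichlet} gives a member whose absolute value at $\xi$ is at most $\exp(-nD^m/(4\cdot m!))$.
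\end{proof}

\section{Application to words in two rotations}\label{sec:ROT}
A {\em word} of length $n$ is a string of $n$ letters from $\{a,a^{-1},b,b^{-1}\}$. It is {\em reduced} if no letter is adjacent to its inverse. For matrices $A$ and $B$, let $w(A,B)$ be the product obtained by substituting them for $a$ and $b$. From now on, $\|\cdot\|$ is the Euclidean operator norm, and ``almost every'' refers to Haar measure when applied to a group.

We wish to bound $\|w(A,B)-I\|$ from below for all nonempty reduced words at once. The comparison with earlier work follows Theorem~\ref{th:rot}.

\subsection{Classical ideas}\label{sec:classic}
Traces of words are polynomials in three parameters. This goes back to Fricke. We include a proof because we need a bound on the size.

\begin{lemma}\label{lem:trace}
For every word $w$ of length at most $n$, there is $T_w\in\ZZ[x,y,z]$ with $\deg T_w=O(n)$ and $L(T_w)\leq e^{O(n)}$ such that, for all $A,B\in\SU(2)$,
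\[
\tr w(A,B)=T_w(\tr A,\tr B,\tr AB).
\]
\end{lemma}
\begin{proof}
Let $x=\tr A$, $y=\tr B$, and $z=\tr AB$. The Cayley--Hamilton theorem and its polarized form give
\[
A^2=xA-I,\qquad B^2=yB-I,\qquad BA=-AB+yA+xB+(z-xy)I.
\]
These imply $ABA=zA+B-yI$, $A^{-1}=xI-A$, and $B^{-1}=yI-B$. Hence right multiplication by each of $A^{\pm1}$ and $B^{\pm1}$ acts on linear combinations of $I,A,B,AB$ through a fixed $4\times4$ matrix over $\ZZ[x,y,z]$. A product of at most $n$ such matrices has entries of degree $O(n)$ and with $L\leq e^{O(n)}$. Finally, the traces of $I,A,B,AB$ are $2,x,y,z$.
\end{proof}

\begin{lemma}\label{lem:null}
If $N\subset\RR^3$ has Lebesgue measure zero, then $(\tr A,\tr B,\tr AB)\notin N$ for almost every $(A,B)\in\SU(2)^2$.
\end{lemma}
\begin{proof}
Write $A$ and $B$ as unit quaternions $\cos\phi+u\sin\phi$ and $\cos\psi+v\sin\psi$, where $u$ and $v$ are unit vectors in $\RR^3$. Let $s=\langle u,v\rangle$. Under Haar measure, $(\phi,\psi,s)$ has a density on $(0,\pi)^2\times(-1,1)$. The three traces are
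\[
2\cos\phi,\qquad2\cos\psi,\qquad2\cos\phi\cos\psi-2s\sin\phi\sin\psi.
\]
This map is a diffeomorphism onto an open subset of $\RR^3$, so preimages of null sets are null.
\end{proof}

\begin{fact}[Hausdorff \cite{Hausdorff}]\label{fact:free}
The group $\SO(3)$ contains a free group of rank $2$, and hence free groups of every finite rank.
\end{fact}

\subsection{A new lower bound}\label{sec:newrot}
We now apply Theorem~\ref{th:main} in the three trace coordinates.

\begin{theorem}\label{th:rot}
For almost every $(A,B)\in\SU(2)^2$, there is a constant $C$ such that every nonempty reduced word $w$ of length $n$ satisfies
\[
\|w(A,B)\pm I\|\geq\exp\left(-Cn^{7/4}\right).
\]
For almost every $(A,B)\in\SO(3)^2$, a bound of the same form holds for $\|w(A,B)-I\|$.
\end{theorem}
\begin{proof}
Let $P_w=4-T_w^2$. Suppose that $W=w(A,B)\in\SU(2)$ has the eigenvalues $e^{\pm i\theta}$. Then
\[
P_w(\tr A,\tr B,\tr AB)=4\sin^2\theta=\|W-I\|^2\,\|W+I\|^2.
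\]
The image of $W$ in $\SO(3)$ is a rotation by the angle $2\theta$, whose distance from the identity is $2|\sin\theta|$. Taking $A$ and $B$ to be lifts of free generators from Fact~\ref{fact:free} shows that $P_w\neq0$ for every nonempty reduced $w$.

Let $\FF_n$ be the set of all $P_w$ with $w$ nonempty, reduced, and of length at most $n$. It has $e^{O(n)}$ members. By Lemma~\ref{lem:trace}, they have size $O(n)$. Apply Theorem~\ref{th:main} with $m=3$ and $\rho_n=n$. By Lemma~\ref{lem:null}, almost every pair $(A,B)$ has a constant $C'$ such that $4\sin^2\theta\geq\exp(-C'n^{7/4})$ for all these words.

Both $\|W-I\|$ and $\|W+I\|$ are at most $2$, so both are at least $|\sin\theta|$. This proves the first claim. The second follows because the covering $\SU(2)\to\SO(3)$ carries Haar measure to Haar measure.
\end{proof}

{\it Remark.} For almost every pair, distinct reduced words of length at most $n$ therefore give matrices at distance at least $\exp(-O(n^{7/4}))$ from each other. So $O(n^{7/4})$ bits of the entries of $A$ and $B$ suffice to tell all of these products apart.

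Kaloshin and Rodnianski \cite{KR} proved the statement of Theorem~\ref{th:rot} with $n^2$ in place of $n^{7/4}$. The difference lies in the number of derivatives that can be small at once. A degree bound only guarantees a derivative of order $O(n)$ that is not small, and in the union bound each order costs a factor $e^{-O(n)}$. Lemma~\ref{lem:jet} with $D$ of order $n^{1/4}$ reduces the order to $O(n^{3/4})$. The conjectured bound has $n$ in place of $n^{7/4}$ \cite{GJS}. Theorem~\ref{th:sharp} with $m=3$ shows what stands in the way: one would have to exclude the possibility that the polynomials $P_w$ imitate high powers of almost arbitrary small polynomials.

\section{Application to words in other matrix groups}\label{sec:MAT}
Trace coordinates are special to $2\times2$ matrices, but the methodology needs only a rational parametrization. This section treats any number of generators in any dimension.

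\subsection{Parametrized families and previous results}\label{sec:prev}
A {\em rational family} with $m$ parameters is a tuple $\mathbf{A}=(A_1,\ldots,A_k)$ of invertible $d\times d$ matrices over the field $\QQ(i)(x_1,\ldots,x_m)$. For almost every $\xi\in\RR^m$, the tuple $\mathbf{A}(\xi)$ is defined and consists of invertible complex matrices. Words are now taken in $k$ letters and their inverses. We measure the distance of a matrix $X$ from the identity and from the scalar matrices by the norms of
\[
\Phi_1(X)=X-I\qquad\mbox{and}\qquad\Phi_2(X)=X-\frac{\tr X}{d}\,I.
\]

The classical method gives the exponent $2$ for every rational family. Better bounds are known for some solvable groups. Aka, Breuillard, Rosenzweig, and de Saxc\'e \cite{ABRS} studied nilpotent Lie groups, where the natural bound is polynomial in $n$. Varj\'u \cite{Varju} obtained the exponent $1$ for a one-parameter family of affine maps of the line. Those results do not cover generic tuples in the groups of Corollary~\ref{cor:groups} below.

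\subsection{A new lower bound}\label{sec:newmat}
Clearing denominators reduces the problem to Theorem~\ref{th:main}.

\begin{theorem}\label{th:family}
Let $\mathbf{A}$ be a rational family with $m$ parameters, and let $j\in\{1,2\}$. For almost every $\xi\in\RR^m$, there is a constant $C$ with the following property. If $w$ is a word of length $n\geq1$ and $\Phi_j(w(\mathbf{A}))$ is not identically zero, then
\[
\|\Phi_j(w(\mathbf{A}(\xi)))\|\geq\exp\left(-Cn^{2-1/(m+1)}\right).
\]
\end{theorem}
\begin{proof}
Choose a nonzero $q\in\ZZ[x_1,\ldots,x_m]$ such that all the matrices $qA_l^{\pm1}$ have entries in $\ZZ[i][x_1,\ldots,x_m]$. Such a $q$ exists, since a common denominator can be multiplied by its coefficientwise complex conjugate.

The entries of $d\,q^n\Phi_j(w(\mathbf{A}))$ then lie in $\ZZ[i][x_1,\ldots,x_m]$. Split each entry into its real and imaginary parts. At least one of the resulting integer polynomials is nonzero; call it $P_w$. It has size $O(n)$, and at a real point $\xi$,
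\[
|P_w(\xi)|\leq d\,|q(\xi)|^n\,\|\Phi_j(w(\mathbf{A}(\xi)))\|.
\]
There are $e^{O(n)}$ words of length at most $n$. Apply Theorem~\ref{th:main} with $\rho_n=n$, and absorb the factor $d\,|q(\xi)|^n$ into $C$.
\end{proof}

For a family with one parameter, the exponent is $\frac32$. For whole groups we obtain the next corollary.

\begin{corollary}\label{cor:groups}
Let $k,d\geq2$, and let $G$ be $\GL_d(\RR)$, $\UU(d)$, or $\SU(d)$. For almost every $\mathbf{g}\in G^k$, there is a constant $C$ such that every nonempty reduced word $w$ of length $n$ satisfies
\[
\|w(\mathbf{g})-I\|\geq\exp\left(-Cn^{2-1/(kd^2+1)}\right).
\]
\end{corollary}
\begin{proof}
Each of these groups contains a free group of rank $k$. For the unitary groups, lift the generators of Fact~\ref{fact:free} to $\SU(2)$. For $\GL_d(\RR)$, use the free subgroups of $\mathrm{SL}_2(\ZZ)$. A scalar matrix in a free group of rank at least $2$ is central, and hence is the identity. So for every nonempty reduced word $w$, the function $\Phi_2(w(\cdot))$ does not vanish identically on $G^k$. Since $\|\Phi_2(X)\|\leq2\|X-I\|$, it suffices to bound $\|\Phi_2(w(\mathbf{g}))\|$ from below.

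For $\GL_d(\RR)$, apply Theorem~\ref{th:family} with the $kd^2$ entries as parameters. For $\UU(d)$, use the Cayley transform $H\mapsto(I+iH)(I-iH)^{-1}$. It is a rational diffeomorphism from the Hermitian matrices, which have $d^2$ real parameters, onto a dense open subset of $\UU(d)$ of full measure. So Theorem~\ref{th:family} applies again with $m=kd^2$.

Finally, multiplying a Haar-random element of $\SU(d)$ by an independent uniformly random scalar of absolute value $1$ gives a Haar-random element of $\UU(d)$. Multiplying the generators by such scalars does not change $\|\Phi_2(w(\mathbf{g}))\|$. Hence the bound for $\UU(d)$ implies the bound for $\SU(d)$.
\end{proof}

\end{document}
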